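\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\beg}{\mathrm{beg}}
\newcommand{\en}{\mathrm{end}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\prof}{\mathrm{prof}}
\newcommand{\dem}{\mathrm{dem}}
\newcommand{\use}{\mathrm{use}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\poly}{\mathrm{poly}}

\title{An Almost Linear Time EPTAS for Minimizing Weighted Flow Time\\ on a Single Machine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the weighted flow time problem, $n$ jobs with release times, processing times, and weights have to be scheduled preemptively on one machine. The cost of a job is its weight times the time from its release to its completion, and the total cost is to be minimized. Armbruster, Rohwedder, and Wiese [STOC 2023] gave a PTAS for this problem. The degree of its running time is exponential in $1/\epsilon$, and to our knowledge no efficient PTAS (EPTAS) was known.

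We give a deterministic $(1+\epsilon)$-approximation algorithm with running time $n\,(\log n)^{2^{O(1/\epsilon)}}\le f(\epsilon)\, n^{1+o(1)}$. Hence, the problem admits an EPTAS, and the dependence on $n$ is optimal up to a factor of $n^{o(1)}$. The known dynamic program stores many exact numbers per subproblem. We show that a slightly more expensive solution needs only one of them to be exact, apart from the sizes of a few expensive jobs, which can be identified without enumerating all jobs. The method also yields a PTAS for weighted tardiness when release times and due dates are ordered in the same way, in particular for the classical problem $1||\sum w_jT_j$.
\end{abstract}

\section{Introduction}

The flow time of a job measures how long it stays in the system, and the weighted sum of flow times is one of the basic objectives in scheduling. We consider it on one machine with preemption. We are given a set $J$ of $n$ jobs, where job $j$ has a release time $r_j\in\N_0$, a processing time (or size) $p_j\in\N$, and a weight $w_j\in\N$. A schedule processes each job $j$ for $p_j$ time units, none of them before $r_j$, and at most one job at a time. If $j$ completes at time $C_j$, its flow time is $C_j-r_j$. We want to minimize $\sum_j w_j(C_j-r_j)$.

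Chekuri and Khanna~\cite{CK02} gave a QPTAS for bounded input data. The first constant approximation ratio in pseudo-polynomial time is due to Batra, Garg, and Kumar~\cite{BGK18}, and Feige, Kulkarni, and Li~\cite{FKL19} showed how to make such algorithms polynomial. Rohwedder and Wiese~\cite{RW21} lowered the ratio to $2+\epsilon$. Finally, Armbruster, Rohwedder, and Wiese~\cite{ARW23} obtained a PTAS (see~\cite{ARW26} for the journal version). The dynamic program (DP) in~\cite{ARW23} takes time $(nP)^{O(K^2)}$, where $P$ is the largest processing time and $K=(2/\epsilon)^{1/\epsilon}$. Together with~\cite{FKL19}, this gives a running time of $n^{(1/\epsilon)^{O(1/\epsilon)}}$.

The problem is strongly NP-hard~\cite{LLLR84}, so it has no FPTAS unless $\mathsf{P=NP}$. This leaves the question whether it has an EPTAS, i.e., a $(1+\epsilon)$-approximation algorithm with running time $f(\epsilon)\,n^{O(1)}$. We show that it does, and that the exponent of $n$ can be taken to be $1+o(1)$.

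\subsection{Our Contribution}

We present a deterministic $(1+\epsilon)$-approximation algorithm for weighted flow time on a single machine with running time
\[
n\,(\log n)^{2^{O(1/\epsilon)}}\ \le\ 2^{2^{O(1/\epsilon)}}\cdot n\cdot 2^{(\log\log n)^2},
\]
for input numbers of arbitrary size (Theorem~\ref{thm:main}). Here, an arithmetic operation on input numbers counts as one step. In the bit model, the algorithm is still an EPTAS.

The algorithm also handles due dates. Suppose that each job has a due date $d_j\ge r_j$, and that the jobs can be numbered so that both the release times and the due dates are non-decreasing. For each fixed $\alpha\in\N$, we approximate the minimum of $\sum_j w_j\max\{0,C_j-d_j\}^\alpha$ within a factor of $1+\epsilon$ in time $n(\log U)^{2^{O(1/\epsilon)}}$, where $U$ bounds $n$ and the input numbers (Theorem~\ref{thm:general}). For $d_j=r_j$ this covers the weighted $\ell_\alpha$-norm of the flow times. For $r_j=0$ and $\alpha=1$ it is, to our knowledge, the first PTAS for $1||\sum w_jT_j$.

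The running time in~\cite{ARW23} comes from the $K^2$ numbers that describe a subproblem. Each of them says how much work of earlier jobs is pending for one deadline. They cannot simply be rounded, since one extra unit of work may push a job behind a long sequence of urgent jobs. We therefore need, for a set of jobs and $k$ deadlines, a short list of solutions such that every solution is dominated \emph{exactly} by one in the list that costs only slightly more.

We construct a list of polylogarithmic length. First, we rewrite the feasibility conditions for the $k$ deadlines as a single covering problem together with $k$ packing constraints. Next, we delay a small fraction of the cheap jobs beyond all $k$ deadlines. This gives the packing constraints multiplicative slack, so only the covering problem has to be treated exactly. A constant number of jobs are too expensive for this, and guessing them directly would again cost $n^{f(\epsilon)}$ time. Instead, we compute how far the cheap jobs alone can solve the covering problem. An exchange argument shows that the next expensive job can be taken from a constant number of candidates determined by this position.

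We build on several known ideas. Shifted hierarchical grids in which a job pays separately on each level are from~\cite{RW21}, following~\cite{BGK18}. A DP that separates the jobs released long before an interval from the others by one number, and that is indexed by rounded costs, appears in the $(6+\epsilon)$-approximation algorithm of~\cite{ARW24}. Our reduction to small numbers uses the overlapping size classes of~\cite{FKL19}, but avoids their set cover step. Rounding costs rather than times, with separate rules for heavy and light jobs, is also the basis of the EPTAS by Megow and Verschae~\cite{MV18} for a machine of varying speed without release times. The main new ingredient is the list construction in Section~\ref{sec:lists}.

Our dependence on $1/\epsilon$ is doubly exponential. We could neither achieve nor rule out a running time of $2^{\poly(1/\epsilon)}n^{O(1)}$. Also, our reduction to small numbers applies only to weighted flow time. For due dates or $\alpha>1$ we obtain a PTAS in general, and an EPTAS if the input numbers are quasi-polynomially bounded.

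\subsection{Other related work}

All objectives above are special cases of the general scheduling problem, for which Bansal and Pruhs~\cite{BP14} gave a polynomial time $O(\log\log P)$-approximation algorithm. For quasi-polynomially bounded processing times, Armbruster, Rohwedder, and Wiese~\cite{ARW25} obtained a quasi-polynomial time $(2+\epsilon)$-approximation algorithm for it, and a QPTAS for weighted tardiness with arbitrary release times and due dates. If all release times are equal, there is a polynomial time $(4+\epsilon)$-approximation algorithm~\cite{CMSV17} and a QPTAS~\cite{AHMVW17}. Constant factor approximations for norms of the flow times are given in~\cite{BGK18,ARW24}.

For weighted completion time with release times, an EPTAS is known even on uniformly related machines~\cite{EL25}. In the online setting, weighted flow time admits logarithmic competitive ratios~\cite{AT18}, but no constant ones~\cite{BC09}, even with randomization~\cite{Lin26}.

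\section{Labeling Problem}

In this section, we first reduce weighted flow time to instances with small numbers. Then we reduce the problem with due dates to a labeling problem on a hierarchical grid.

We assume that $1/\epsilon\ge2$ is an integer and that $n\ge4$. Logarithms are binary. We prove ratios of $1+O(\epsilon)$, which suffices by rescaling $\epsilon$. For a set of jobs $X$ we write $p(X):=\sum_{j\in X}p_j$. We use the following classical fact about the earliest-deadline-first rule (EDF).

\begin{lemma}[\cite{Horn74}, see also \cite{BP14}]\label{lem:edf}
Given deadlines $D_j\ge r_j$, there is a preemptive schedule meeting all of them if and only if $p(\{j: s\le r_j,\ D_j\le t\})\le t-s$ for all $s\le t$. In this case, EDF computes such a schedule in time $O(n\log n)$.
\end{lemma}

We call such deadlines \emph{feasible}. EDF is idle only if no job is available, and for integral input its completion times are integral. By applying it to the completion times of an optimal schedule, we can assume both properties for the optimum. We denote its completion times by $C^*_j$ and its cost by $\OPT$.

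In the next lemma, arithmetic operations include integer division, shifts, and $\lfloor\log(\cdot)\rfloor$.

\begin{lemma}\label{lem:numbers}
Using $O(n\log n/\epsilon)$ arithmetic operations, we can reduce an instance of weighted flow time to instances with $O(n/\epsilon)$ jobs in total and all numbers bounded by $(n/\epsilon)^{O(1/\epsilon)}$, such that $(1+O(\epsilon))$-approximate solutions for them yield a $(1+O(\epsilon))$-approximate solution for the given instance.
\end{lemma}

\begin{proof}
Let $q$ be the smallest power of two with $q\ge 8n^3/\epsilon$. Job $j$ is in \emph{band} $b$ if $q^b\le p_j<q^{b+1}$. We try each offset $o\in\{0,\dots,1/\epsilon-1\}$ and keep the best resulting schedule. For each integer $b\equiv o \pmod{1/\epsilon}$, let $G_b$ consist of the jobs in the bands $b,\dots,b+1/\epsilon$. The jobs in band $b$ are \emph{low} in $G_b$ and the others are \emph{high}. Each job is high in exactly one group and low in at most one. For each nonempty $G_b$, let $I_b$ be the instance with the jobs $G_b$ in which the size of every high job is increased by $nq^b$.

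Given schedules for all $I_b$, let $D_j$ be the latest completion time of $j$ in them. Meeting these deadlines costs at most the sum of the costs of the schedules. To see that they are feasible, consider a nonempty set $X=\{j:s\le r_j,\ D_j\le t\}$, and let $G_b$ be the group in which a largest job of $X$ is high. The jobs in $X\setminus G_b$ have size less than $q^b$. The schedule for $I_b$ processes $X\cap G_b$ within $[s,t]$, so $t-s\ge p(X\cap G_b)+nq^b\ge p(X)$.

Next, we bound the optimal cost of $I_b$. Let $\Delta:=n^2q^b$, which bounds the total increase of the sizes, and let $E:=4n\Delta$. Then $2E\le\epsilon q^{b+1}$. Restrict the optimal schedule of the given instance to $G_b$, and cut the time axis into windows of length $E$. Consider a window with less than $\Delta$ idle time. The jobs that are processed for at least $\Delta$ time units in it fill at least $E-(n+1)\Delta\ge E/2$ of the window. If one of these jobs is high, we mark it. Otherwise, we mark one of minimum weight among them. We set $D_j:=C^*_j+2E$ for all marked jobs and $D_j:=C_j^*$ for the other jobs in $G_b$.

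These deadlines are feasible for $I_b$. Indeed, let $X=\{j\in G_b:s\le r_j,\ D_j\le t\}$. For the original sizes we have $p(X)\le t-s$, which suffices if $X$ contains no high job. Otherwise $t-s\ge2E$, and $[t-2E,t]\subseteq[s,t]$ contains a window. For at least $\Delta$ time units of this window, the machine is idle or processes a marked job $j$. In the latter case $D_j=C^*_j+2E>t$, so $j\notin X$. Hence $p(X)\le t-s-\Delta$.

Marking a high job increases its cost by a factor of at most $1+\epsilon$. If a low job $j$ is marked in a window, then $2Ew_j$ is at most four times the sum over the low jobs $i$ of $w_i$ times the time spent on $i$ in this window. Thus, marking low jobs costs at most $4\sum_{i\text{ low}}w_ip_i$ in total. Let $\OPT_o$ be the cost, in the optimal schedule, of the jobs that are low in some group. The optimal costs of all $I_b$ sum up to at most $(1+\epsilon)(\OPT+\OPT_o)+4\OPT_o$, and for some offset we have $\OPT_o\le\epsilon\OPT$.

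It remains to shrink the numbers in $I_b$. We round all release times and sizes up to multiples of $u:=q^{b-1}$. By Lemma~\ref{lem:edf}, feasible deadlines remain feasible if we add $(n+1)u\le\epsilon q^b$ to them. Conversely, a flow time changes by at most $u$ when we undo the rounding. Since all sizes are at least $q^b$, we lose a factor of $1+O(\epsilon)$. We split the instance into its maximal busy periods, which are the same for all schedules without unnecessary idle time. We shift each of them to start at time $0$ and take $u$ as the time unit. Then all times are integers of at most $T':=3nq^{1/\epsilon+2}$. Finally, in each such instance we round the weights up to multiples of $\epsilon w_{\max}/(nT')$, where $w_{\max}$ is its largest weight, and scale them to integers (cf.~\cite{CK02}). The rounding adds at most $\epsilon w_{\max}$ to the cost of a schedule without unnecessary idle time, and each schedule costs at least $w_{\max}$.
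\end{proof}

From now on, we consider the more general problem from the introduction. The jobs are $1,\dots,n$ with $r_1\le\dots\le r_n$ and integral due dates $d_1\le\dots\le d_n$, where $r_j\le d_j$. The objective is $\sum_jw_j\max\{0,C_j-d_j\}^\alpha$ for a fixed $\alpha\in\N$, on which hidden constants may depend. Let $U$ be an upper bound on $n$ and all input numbers, and let $T:=d_n+p(J)$.

The earliest time by which a set of jobs $X$ can be finished is
\[
\fin(X):=\max_{j\in X}\big(r_j+p(\{i\in X:i\ge j\})\big),\qquad \fin(\emptyset):=-\infty .
\]
This function is monotone in $X$, and $\fin(J)\le T$. By Lemma~\ref{lem:edf}, integral deadlines $D_j\ge r_j$ are feasible if and only if $\fin(\{j:D_j\le t\})\le t$ for each integer $t$. If every job in $X$ has a smaller index than every job in $Y$, then
\begin{equation}\label{eq:concat}
\fin(X\cup Y)=\max\{\fin(X)+p(Y),\ \fin(Y)\}.
\end{equation}

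\paragraph*{Hierarchical grid.}
Let $h$ be the smallest odd integer with $h\ge13\cdot2^\alpha/\epsilon$, and let $K:=2^h$. The grid depends on two parameters $\theta\in\{1,\dots,h\}$ and $\theta'\in\{0,\dots,h-1\}$, and we try all $h^2$ choices. (Using an odd number of shifts is an idea of Chan~\cite{Chan98}.) Let $L_0:=1$ and $L_\ell:=2^\theta K^{\ell-1}$ for $\ell\ge1$. Let $\ell_{\max}$ be minimal with $L_{\ell_{\max}}\ge h(T+1)$, and let $\sigma:=\lfloor\theta'L_{\ell_{\max}}/h\rfloor$. The \emph{root} is the interval $[-\sigma,L_{\ell_{\max}}-\sigma)$, which contains $[0,T]$. For each $\ell\le\ell_{\max}$ we partition the root into intervals of length $L_\ell$, the \emph{cells of height $\ell$}. For a cell $C$ we write $C=[\beg(C),\en(C))$ and denote its length by $\len(C)$. A cell $C$ of positive height consists of $k\le K$ cells of the next smaller height. These are its \emph{children} $C^{(1)},\dots,C^{(k)}$, from left to right. All times $t$ below are integers.

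\paragraph*{Pieces.}
A job $j$ is \emph{old} for a cell $C$ if $d_j\le\beg(C)-\len(C)+1$. The old jobs for $C$ form a prefix of $1,\dots,n$. No job is old for the root, and $j$ is old for $[t,t+1)$ if and only if $d_j\le t$. With $C^{(0)}:=C$, a job that is old for $C^{(i-1)}$ is also old for $C^{(i)}$. The \emph{piece} $J_i(C)$ consists of the jobs that are old for $C^{(i)}$ but not for $C^{(i-1)}$, and we let $J(C):=J_1(C)\cup\dots\cup J_k(C)$.

If $j\in J(C)$, then $j$ is not old for $C$ and $d_j<\en(C)$. For each height, at most two cells have these two properties: the cell containing $d_j$ and the next one.

\paragraph*{Labels.}
A \emph{labeling} chooses for each cell $C$ of positive height and each job $j\in J_i(C)$ a label $x_j(C)\in\{i,\dots,k+1\}$. The label $l$ promises that $j$ is finished before $C^{(l)}$ begins, and the label $k+1$ promises nothing. The label $i$ is free, and a label $l>i$ costs $w_j(\en(C^{(l-1)})-d_j)^\alpha$. Labels of the same job in different cells are chosen independently, and the cost of a labeling is the sum of all label costs. For $l>i$ we have
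\begin{equation}\label{eq:ratio}
\len(C)/K\ \le\ \en(C^{(l-1)})-d_j\ \le\ 2\,\len(C),
\end{equation}
since $j$ is old for $C^{(i)}$ but not for $C$.

\paragraph*{Constraints.}
Let $X_l(C):=\{j\in J(C):x_j(C)\le l\}$. For a time $t$ in the root, let $X(t)$ be the union of the sets $X_l(C)$ over all pairs $(C,l)$ with $t\in C^{(l)}$. A labeling is \emph{feasible} if $\fin(X(t))\le t$ for each such $t$. Note that each job $j$ with $d_j\le t$ lies in $J_1(C)\cup\dots\cup J_l(C)$ for exactly one of these pairs, and that the jobs belonging to higher cells have smaller indices.

\begin{lemma}\label{lem:reduction}
From a feasible labeling we can compute a schedule of at most the same cost. For at least one of the $h^2$ grids there is a feasible labeling of cost at most $(1+\epsilon)\OPT$.
\end{lemma}

\begin{proof}
Given a feasible labeling, let $D_j$ be the maximum of $d_j$ and the values $\en(C^{(x_j(C)-1)})$ over all cells $C$ in which the label of $j$ is not free. Then $\sum_jw_j(D_j-d_j)^\alpha$ is at most the cost of the labeling. Suppose that $D_j\le t\le T$. Let $(C,l)$ be the pair with $t\in C^{(l)}$ and $j\in J_1(C)\cup\dots\cup J_l(C)$. If $x_j(C)>l$, then $D_j\ge\en(C^{(l)})>t$, a contradiction. So $j\in X(t)$. Together with $\fin(J)\le T$, this shows that the deadlines are feasible, and we apply EDF.

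For the second claim, we give $j\in J_i(C)$ the smallest label $l\ge i$ such that $l=k+1$ or $C^*_j\le\beg(C^{(l)})$. The optimal schedule finishes $X(t)$ by time $t$, so this labeling is feasible. We choose $\theta$ and $\theta'$ uniformly at random and bound the expected cost of a job $j$. Let $F:=C^*_j-d_j$. If $j\in J_i(C)$ gets a label $l>i$ in a cell $C$ of height $\ell$, then
\[
C_j^*\ge\beg(C^{(l-1)})+1\ge d_j+L_{\ell-1}.
\]
Hence $F\ge L_{\ell-1}$, and the label costs at most $w_j(F+L_{\ell-1}-1)^\alpha$. In particular, $j$ pays nothing if $F\le0$.

Otherwise, let $\lambda$ be maximal with $L_\lambda\le F$, and let $\tilde L:=L_\lambda$ if $\lambda\ge1$ and $\tilde L:=0$ if $\lambda=0$. By~\eqref{eq:ratio}, at the heights $1,\dots,\lambda$ the job pays at most $\sum_{\ell=1}^\lambda2w_j(2L_\ell)^\alpha\le4w_j(2\tilde L)^\alpha$. Above height $\lambda+1$ it pays nothing. At height $\lambda+1$ it pays at most twice, each time at most $w_j(F+\tilde L)^\alpha$. Paying twice requires the event $\mathcal E$ that a cell of height $\lambda+1$ begins strictly between $d_j$ and $C^*_j$. Since $\tilde L\le F$, the total payment is at most
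\[
w_jF^\alpha\big(1+5\cdot2^\alpha\tilde L/F+2^\alpha\mathbf 1_{\mathcal E}\big).
\]
Each number $2^e$ with $e\ge1$ occurs in the sequence $L_1,L_2,\dots$ with probability $1/h$. Summing geometric series gives $\mathbb E[\tilde L/F]\le2/h$ and $\mathbb E[F/L_{\lambda+1}]\le2/h$. Now fix $\theta$ and let $L:=L_{\lambda+1}$. As $h$ is odd and $L_{\ell_{\max}}/L$ is a power of two, $\theta'L_{\ell_{\max}}/h$ modulo $L$ is uniform on $\{0,L/h,\dots,(h-1)L/h\}$. The event $\mathcal E$ says that this value lies in a certain cyclic interval of length less than $F$, which has probability at most $F/L+1/h$. Thus $\Pr[\mathcal E]\le3/h$, and the expected payment is at most $(1+13\cdot2^\alpha/h)w_jF^\alpha\le(1+\epsilon)w_jF^\alpha$.
\end{proof}

\section{Candidate Lists for a Single Piece}\label{sec:lists}

Our DP will label one piece at a time. In this section we study the resulting subproblem on its own.

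We are given jobs $1,\dots,N$, which in this section are numbered by \emph{non-increasing} release times. We call $j$ the \emph{position} of job $j$ and write $[1,j]$ for everything at positions up to $j$. Thus, $\fin(X)=\max_{j\in X}(r_j+p(X\cap[1,j]))$. We are also given integral deadlines $c_1\le\dots\le c_k$ with $c_1\ge r_j$ for all $j$, an integer $\Lambda$, and integral label costs
\[
0=\gamma_j(1)<\gamma_j(2)\le\dots\le\gamma_j(k+1)\le\Lambda\gamma_j(2).
\]
Let $V\ge4$ bound $N$ and all sizes, times, and costs. A labeling $x\in\{1,\dots,k+1\}^N$ has $\cost(x):=\sum_j\gamma_j(x_j)$ and defines the sets $X_l:=\{j:x_j\le l\}$. It is \emph{feasible} if $\fin(X_l)\le c_l$ for all $l\le k$. Its \emph{profile} is the vector with the entries
\[
\prof_l(x):=\min_{l\le l'\le k}\big(c_{l'}-p(X_{l'})\big),\qquad l=1,\dots,k.
\]
These are the deadlines that remain for jobs released earlier, so larger profiles are better. Inequalities between vectors are meant coordinatewise.

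\begin{lemma}\label{lem:list}
Let $1/\delta\in\N$. In time $N(\log V)^{\poly(k\Lambda/\delta)}$ we can compute a list of $(\log V)^{\poly(k\Lambda/\delta)}$ feasible labelings such that for every feasible labeling $x^*$ the list contains a labeling $x$ with $\prof(x)\ge\prof(x^*)$ and $\cost(x)\le(1+16\delta)\cost(x^*)$.
\end{lemma}

The idea is to look at the work that is unfinished at time $c_1$. There must be enough of it, so that the other work fits before $c_1$. This is a covering condition that does not distinguish between the labels $2,\dots,k+1$. Also, the unfinished work with label at most $l$ must fit between $c_1$ and $c_l$. These are packing conditions that do not involve release times. We will satisfy the former exactly and create slack in the latter. For the rest of the section, fix a feasible labeling $x^*$.

\subsection{Covering and packing}

Define $g_l:=c_l-c_1$ and $\dem(j):=r_j+p([1,j])-c_1$. A labeling $x$ is feasible if and only if $r_j+p(X_l\cap[1,j])\le c_l$ for all $j$ and $l$. (For $j\notin X_l$, this inequality follows from the one for the last job in $X_l\cap[1,j]$, or from $r_j\le c_1$ if there is no such job.) Equivalently,
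\begin{equation}\label{eq:good}
g_l+p(\{i\in[1,j]:x_i>l\})\ge\dem(j)\qquad\text{for all }l\le k
\end{equation}
must hold for each $j\le N$.

We bring the requirement on the profile into the same form. Let $\pi_l:=\prof_l(x^*)-c_1+p([1,N])$, so that $\pi_1\le\dots\le\pi_k$. Then $\prof(x)\ge\prof(x^*)$ if and only if $g_l+p(\{i\le N:x_i>l\})\ge\pi_l$ for all $l$. For each $l\in\{2,\dots,k\}$ we introduce a \emph{dummy} at position $N+1$ with size $\pi_l-\pi_{l-1}$, the fixed label $l$, and no cost. We set $\dem(N+1):=\pi_k$. The dummies with a label larger than $l$ have total size $\pi_k-\pi_l$, so the requirement on the profile is exactly~\eqref{eq:good} for $j=N+1$. The dummies appear only in the analysis.

We call $x$ \emph{good} if it satisfies~\eqref{eq:good} for all $j\le N+1$. So $x^*$ is good, and our list must contain a cheap good labeling.

\begin{lemma}\label{lem:amounts}
A labeling $x$ is good if and only if there are \emph{amounts} $\xi_i\in[0,p_i]$ for the jobs and dummies such that
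\begin{align}
\xi([1,j])&\ge\dem(j)&&\text{for all }j\le N+1,\label{eq:cover}\\
\xi(\{i:x_i\le l\})&\le g_l&&\text{for all }l\le k.\label{eq:pack}
\end{align}
\end{lemma}

\begin{proof}
Given such amounts, we have $p(\{i\in[1,j]:x_i>l\})\ge\xi([1,j])-g_l\ge\dem(j)-g_l$. Conversely, let $x$ be good. We go through the jobs and dummies by position and give each the largest amount that is allowed by its size and by~\eqref{eq:pack}. After position $j$, let $l$ be the largest index for which~\eqref{eq:pack} is tight. It exists since $g_1=0$. Every $i\in[1,j]$ with $x_i>l$ has received the amount $p_i$, since otherwise a constraint with an index of at least $x_i$ would be tight. Hence $\xi([1,j])=g_l+p(\{i\in[1,j]:x_i>l\})\ge\dem(j)$.
\end{proof}

Note that jobs with label $1$ always have amount $0$.

\subsection{Covering with approximate budgets}

We next give a subroutine that meets covering constraints exactly and $k$ budgets approximately. For a labeling $x$ of a subset of the jobs, define its \emph{usage} and its \emph{coverage} by
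\begin{align*}
\use(x)&:=\big(\cost(x),\ p(\{j:x_j=2\}),\ \dots,\ p(\{j:x_j=k\})\big),\\
\cov_x(j)&:=p(\{i\le j:x_i\ge2\}).
\end{align*}
The label $k+1$ affects only the first coordinate of the usage.

\begin{lemma}\label{lem:budget}
Suppose that we are given a subset of the jobs, demands $f(1),\dots,f(N)$, a vector $B\in\mathbb Q^k_{\ge0}$, and $\eta\in(0,1]$. In time $N(\Lambda\log V/\eta)^{O(k^2)}$ we can either find a labeling $x'$ of this subset with $\use(x')\le(1+\eta)B$ and $\cov_{x'}\ge f$, or conclude that no labeling $x$ of it satisfies $\use(x)\le B$ and $\cov_x\ge f$.
\end{lemma}

\begin{proof}
If $B_1=0$, we only need to test the labeling that uses label $1$ everywhere. So assume that $B_1>0$, and let $\zeta:=\eta/9$. The \emph{type} of a job $j$ is the vector $(\rho(2),\dots,\rho(k+1))$ of powers of $1+\zeta$ with
\[
\rho(l)p_j\le\gamma_j(l)<(1+\zeta)\rho(l)p_j .
\]
Let $R=O(\log V/\zeta)^k$ be an upper bound on the number of types, and let $\tau:=\zeta B_1/(kR)$. The \emph{price} of $j$ is $\gamma_j(k+1)$, and $j$ is \emph{tiny} if its price is at most $\tau$.

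For each type, we \emph{keep} its tiny jobs in the order of their positions until their total price reaches $2\Lambda B_1$ or none is left. The other tiny jobs get label $1$. The kept jobs have a total price of at most $3R\Lambda B_1$. We cut $[1,N]$ into consecutive \emph{blocks}, closing a block as soon as the kept jobs in it have a total price of at least $\tau$. Then there are at most $3R\Lambda B_1/\tau+1$ blocks, and in each of them the kept jobs have a total price of at most $2\tau$. A \emph{bundle} is the set of kept jobs of one type in one block. A \emph{unit} is a bundle or a job that is not tiny. A labeling is \emph{coarse} if it is constant on each bundle.

Suppose that $x$ satisfies $\use(x)\le B$ and $\cov_x\ge f$. We first make it coarse, changing only tiny jobs. Fix a type. Let $s_l$ be the total size of its tiny jobs with label $l$ in $x$, and let $s:=s_2+\dots+s_{k+1}$. These jobs have a total price of at most $\Lambda B_1$, so $s\le\Lambda B_1/\rho(k+1)$. If not all tiny jobs of the type are kept, then the kept ones have a total size of at least $2\Lambda B_1/((1+\zeta)\rho(k+1))$. So in any case, their total size is at least $s$.

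We place the bundles of the type on the real line as consecutive half-open intervals starting at $0$, in the order of their positions and with their total sizes as lengths. Likewise, we partition $[0,s)$ into intervals of lengths $s_2,\dots,s_{k+1}$. A bundle that is contained in the interval for $s_l$ gets label $l$. At most $k$ other bundles meet $[0,s)$, and they get label $k+1$. The remaining bundles get label $1$. Now the tiny jobs of this type with a label of at least $2$ form a prefix of total size at least $s$, so the coverage has not decreased at any position. The coordinates $2,\dots,k$ of the usage have not increased. After treating all types, we have a coarse labeling $\bar x$ with $\cov_{\bar x}\ge f$ and cost at most $(1+\zeta)B_1+2kR\tau=(1+3\zeta)B_1$. A job that is not tiny costs more than $\tau/\Lambda$ if its label is not $1$. So $\bar x$ gives a label of at least $2$ to at most
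\[
M:=\lceil\Lambda B_1/\tau+R(3R\Lambda B_1/\tau+1)\rceil=O(k\Lambda R^3/\zeta)
\]
units.

We search for a coarse labeling by dynamic programming. For each unit and label, we round coordinate $l$ of its usage up to a multiple of $\zeta B_l/M$. If $B_l=0$, we forbid label $l$. The rounded usage of $\bar x$ is at most $(1+4\zeta)B$. We treat the blocks from left to right. Within a block, we first go through its positions $j$ in order, label job $j$ if it is not tiny, and perform the following test:
\begin{quote}
the total size of the units that have received a label of at least $2$ so far, plus the total size of \emph{all} kept jobs of the current block at positions up to $j$, must be at least $f(j)$.
\end{quote}
Afterwards, we label the bundles of the block one by one. After each step and for each rounded usage of at most $(1+4\zeta)B$, we store one partial labeling that has passed all tests. We choose it such that the total size of its units with a label of at least $2$ is maximal. Later tests depend on a partial labeling only through this size, and $\bar x$ passes all tests. Hence, if $x$ exists, we find a coarse labeling that passes all tests and has usage at most $(1+4\zeta)B$. There are $O(M/\zeta)^k$ rounded usages, which gives the claimed running time.

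Finally, we repair the labeling that we found. For each type, we go through its kept jobs with label $1$ in the order of their positions. We give them label $k+1$ until their total price reaches $4\tau$ or none is left. This costs at most $5R\tau\le5\zeta B_1$, so the resulting labeling $x'$ has usage at most $(1+9\zeta)B=(1+\eta)B$.

To verify that $\cov_{x'}(j)\ge f(j)$, fix a type. Its contribution to the test at $j$ consists of bundles of earlier blocks with a label of at least $2$, and of a subset of one further bundle. This subset has a total size of at most $2\tau/\rho(k+1)$. Either all kept jobs of the type in $[1,j]$ have a label of at least $2$ in $x'$, or the repair has added jobs of the type in $[1,j]$ with a total size of at least $4\tau/((1+\zeta)\rho(k+1))\ge2\tau/\rho(k+1)$. In both cases, the type contributes at least as much to $\cov_{x'}(j)$ as to the test.
\end{proof}

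We use Lemma~\ref{lem:budget} through two binary searches, each of which calls it $O(\log V)$ times.
\begin{itemize}
\item \textsc{Reach}$(f,B)$ searches over the prefixes of $[1,N]$, dropping the demands after the prefix. It returns a position $y'\le N+1$ and a labeling $x'$ with $\use(x')\le(1+\eta)B$ that meets the demands at all positions before $y'$. If $y'\le N$, the call for the prefix $[1,y']$ has failed. Therefore, if some labeling with usage at most $B$ meets the demands at all positions before $y\le N+1$, then $y'\ge y$.
\item \textsc{Total}$(f,B)$ searches over an additional integral demand at position $N$. If some labeling $x$ satisfies $\use(x)\le B$ and $\cov_x\ge f$, it returns a labeling $x'$ with $\use(x')\le(1+\eta)B$, $\cov_{x'}\ge f$, and $\cov_{x'}(N)\ge\cov_x(N)$.
\end{itemize}

\subsection{Light and heavy jobs}

We put the labeling that uses only label $1$ into our list if it is feasible. So we can assume that $\cost(x^*)>0$. Let $W$ be the power of two with $\cost(x^*)\le W<2\cost(x^*)$, and define
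\[
\beta:=\delta/\Lambda,\qquad m:=2k\Lambda/\delta,\qquad\eta:=\beta/(2m+3).
\]
A job $j$ is \emph{heavy} if $\gamma_j(2)>W/m$ and \emph{light} otherwise. At most $m$ heavy jobs have a label of at least $2$ in $x^*$. We first create slack for the light jobs.

\begin{lemma}\label{lem:slack}
There are a labeling $x^0$, amounts $\xi_i\in[0,p_i]$ satisfying~\eqref{eq:cover}, and numbers $Z_2,\dots,Z_k$, each of them $0$ or a power of $1+\eta$ with a non-negative exponent, such that
\begin{enumerate}
\item[(a)] $x^0$ agrees with $x^*$ on the heavy jobs, and $\cost(x^0)\le\cost(x^*)+2\delta W$,
\item[(b)] each job with label $1$ has amount $0$, and each other light job $j$ has amount $p_j$,
\item[(c)] for $2\le l\le k$, the light jobs with label $l$ have a total size of at most $Z_l/(1+\eta)^{2m+2}$, and
\item[(d)] $Z_2+\dots+Z_l+\xi(\{i\text{ heavy or dummy}:x^0_i\le l\})\le g_l$ for all $l\le k$.
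\end{enumerate}
\end{lemma}

\begin{proof}
We start with $x^*$ and the amounts from Lemma~\ref{lem:amounts}. For each $l\in\{2,\dots,k\}$ we do the following. Let $z_l$ be the total amount of the light jobs with label $l$. We redistribute it among these jobs, filling them up to their sizes in the order of their positions. This does not decrease any sum $\xi([1,j])$. The jobs that end up with amount $0$ get label $1$. At most one job is filled partially, and it gets label $k+1$.

The light jobs that still have label $l$ have a total size of at most $z_l$. Let $\omega_l$ be the sum of their values $\gamma_j(2)$. We sort them non-increasingly by $p_j/\gamma_j(2)$, and we give label $k+1$ to the shortest prefix whose values $\gamma_j(2)$ sum up to at least $\beta\omega_l$. This sum is at most $\beta\omega_l+W/m$, and the prefix contains at least a $\beta$-fraction of the total size. So the total size $z_l'$ of the remaining light jobs with label $l$ is at most $(1-\beta)z_l$.

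In the end, we raise the amount of each light job with label $k+1$ to its size. Then~\eqref{eq:cover} and (b) hold. Since $\sum_l\omega_l\le W$, the cost has increased by at most $\Lambda(\beta W+2kW/m)=2\delta W$, which gives~(a). Let $Z_l:=0$ if $z'_l=0$, and otherwise let $Z_l$ be the smallest power of $1+\eta$ that is at least $(1+\eta)^{2m+2}z'_l$. Then (c) holds. Also, $Z_l\le(1+\eta)^{2m+3}z_l'\le e^\beta(1-\beta)z_l\le z_l$, so (d) follows from~\eqref{eq:pack} for $x^*$.
\end{proof}

We now describe the algorithm for Lemma~\ref{lem:list}. To \emph{guess} a value means to try all options for it. We guess $W$ and $Z_2,\dots,Z_k$. We maintain a set $H$ of heavy jobs whose labels and amounts are fixed, starting with $H=\emptyset$. It defines the residual demands $f_H(j):=\dem(j)-\xi(H\cap[1,j])$ for $j\le N$. We guess a number between $0$ and $m$ and perform that many \emph{rounds}, each of which consists of the following steps.
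\begin{enumerate}
\item Guess a vector $B$ whose entries are $0$ or powers of $1+\eta$ in $[1,2NV]$. Call \textsc{Reach}$(f_H,B)$ for the light jobs, and let $y'$ be the returned position.
\item Guess a label $l\in\{2,\dots,k+1\}$ and a multiple $\Gamma\le W$ of $\delta W/m$. Among the heavy jobs $j\le y'$ with $\gamma_j(l)\le\Gamma$, the $m+1$ largest ones are the \emph{candidates} (all of them if there are fewer). Guess a candidate $a'\notin H$.
\item Add $a'$ to $H$ with label $l$. Give it the largest amount in $[0,p_{a'}]$ for which
\begin{equation}\label{eq:greedy}
Z_2+\dots+Z_i+\xi(\{j\in H:x_j\le i\})\le g_i\qquad\text{for all }i\le k.
\end{equation}
\end{enumerate}
After the last round, we guess one more vector $B$ and call \textsc{Total}$(f_H,B)$ for the light jobs. We combine the returned labeling with the labels of $H$ and give label $1$ to all other heavy jobs. If the result is feasible, we add it to the list. A sequence of guesses for which some step is impossible is discarded.

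For the analysis, let $u^0$ be the usage of the light jobs in $x^0$. A \emph{witness after $t$ rounds} is a labeling $x$ with amounts $\xi_i\in[0,p_i]$ such that
\begin{enumerate}
\item[(W1)] it agrees with the labels and amounts of $H$, and it satisfies~\eqref{eq:cover} and the properties (b) and (d) of Lemma~\ref{lem:slack} (with $x$ in place of $x^0$),
\item[(W2)] the usage of its light jobs is at most $(1+\eta)^{2t}u^0$, and
\item[(W3)] it gives a label of at least $2$ to as many heavy jobs as $x^*$ does, their cost exceeds the cost of the heavy jobs in $x^*$ by at most $t\delta W/m$, and those that are not in $H$ have the same label as in $x^*$.
\end{enumerate}
A heavy job is \emph{open} if it is not in $H$ and its label in the witness is at least $2$. Lemma~\ref{lem:slack} provides a witness after $0$ rounds.

\begin{lemma}\label{lem:round}
If there is a witness after $t$ rounds with an open job, then for some guesses in the next round there is a witness after $t+1$ rounds.
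\end{lemma}

\begin{proof}
In this proof, usage and coverage refer to the light jobs only. Let $(x,\xi)$ be the witness. Let $y$ be the first position in $[1,N]$ with $\cov_x(y)<f_H(y)$, or $y:=N+1$ if there is none. There is an open job $a\le y$: for $y\le N$ this follows from~\eqref{eq:cover}, and for $y=N+1$ any open job will do. Let $B$ be the usage of the light jobs before $y$ in $x$, with each positive entry rounded up to a power of $1+\eta$. Then \textsc{Reach}$(f_H,B)$ returns a position $y'\ge y$ and a labeling $x'$. We modify the witness in three steps.

First, we ensure that
\begin{equation}\label{eq:star}
\text{the light jobs and $H$ alone satisfy~\eqref{eq:cover} at all positions before $y'$.}
\end{equation}
This holds already if $y'=y$. If $y'>y$, we relabel the light jobs. A job $j>y$ with $x_j\ge2$ keeps its label, and every other light job $j$ gets the label $x'_j$. The amounts are set according to~(b). The new coverage is at least $\cov_{x'}$, which gives~\eqref{eq:star}. Moreover, since $y<y'$ we have
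\[
\cov_{x'}(y)\ge f_H(y)>\cov_x(y).
\]
So at each position $j\ge y$, the new coverage is at least $\cov_{x'}(y)+\cov_x(j)-\cov_x(y)>\cov_x(j)$. Hence~\eqref{eq:cover} still holds everywhere, including position $N+1$. The new usage is at most $\use(x')$ plus the old usage of the jobs after $y$, and thus at most $(1+\eta)^2$ times the old usage. This gives (W2). By~\eqref{eq:star}, in the remaining two steps we need to check~\eqref{eq:cover} only at positions $j\ge y'$.

Second, we exchange $a$ for a candidate. Let $l:=x_a$, and let $\Gamma$ be $\gamma_a(l)$ rounded up to a multiple of $\delta W/m$. By (W3) we have $\gamma_a(l)\le W$, and hence $\Gamma\le W$. If $a$ is a candidate, let $a':=a$. Otherwise, since $a\le y'$ and $\gamma_a(l)\le\Gamma$, there are $m+1$ candidates, each of size at least $p_a$. By (W3), one of them has label $1$ in the witness. Let $a'$ be this job. We give it the label and the amount of $a$, and we give $a$ label $1$ and amount $0$. As $a,a'\le y'$, the sums $\xi([1,j])$ for $j\ge y'$ do not change. Property (d) is not affected, and the cost increases by at most $\delta W/m$.

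Third, we add $a'$ to $H$ and adjust its amount. By (d), the amount of $a'$ in the witness satisfies~\eqref{eq:greedy}. So the algorithm chooses an amount that is larger by some $\Delta\ge0$. We raise $\xi_{a'}$ by $\Delta$. In return, we lower the amounts of the remaining open jobs and of the dummies, in non-decreasing order of their labels, until we have removed $\Delta$ in total or all these amounts are $0$. For $j\ge y'$, the sum $\xi([1,j])$ gains $\Delta$ and loses at most $\Delta$, so~\eqref{eq:cover} holds. Now consider (d) for an index $i\le k$. If the whole amount $\Delta$ was removed at labels of at most $i$, then its left-hand side has not increased. Otherwise, all open jobs and dummies with a label of at most $i$ now have amount $0$, and (d) coincides with~\eqref{eq:greedy}. Thus (W1) and (W3) hold after $t+1$ rounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
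By (W3) and Lemma~\ref{lem:round}, for suitable guesses there is a witness without open jobs after $t\le m$ rounds. By~\eqref{eq:cover}, its light jobs meet the demands $f_H$ on $[1,N]$. Let $B$ be their usage, rounded up as before. Then \textsc{Total}$(f_H,B)$ returns a labeling of the light jobs that meets the demands $f_H$, has at least the coverage of the witness at position $N$, and has usage at most $(1+\eta)^{2m+2}u^0$.

Let $x$ be the resulting labeling of all jobs. We define the amounts of the light jobs according to (b) and take all other amounts from the witness. Then~\eqref{eq:cover} holds for all $j\le N+1$. By (c), the light jobs with label $l$ have a total size of at most $Z_l$, so (d) implies~\eqref{eq:pack}. By Lemma~\ref{lem:amounts}, $x$ is good. Hence it is in our list and $\prof(x)\ge\prof(x^*)$. Using $(1+\eta)^{2m+2}\le e^\beta\le1+2\delta$ and $W\le2\cost(x^*)$, we get
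\[
\cost(x)\le(1+2\delta)\big(\cost(x^*)+2\delta W\big)+\delta W\le(1+16\delta)\cost(x^*).
\]

There are $O(\log V)$ options for $W$ and $O(\log V/\eta)^k$ options for $(Z_2,\dots,Z_k)$ and for each vector $B$. In each round there are $O(km^2/\delta)$ options for $(l,\Gamma,a')$. Since there are at most $m$ rounds and $\log V\ge2$, the number of sequences of guesses is $(\log V)^{\poly(k\Lambda/\delta)}$. Each of them needs $O(m\log V)$ calls to Lemma~\ref{lem:budget} and otherwise time $N\cdot\poly(m,\log V)$.
\end{proof}

\section{Dynamic Program}

We return to the labeling problem for a fixed grid, with the original numbering of the jobs. Our DP works from the leaves of the grid to the root. By~\eqref{eq:concat}, the labels chosen inside a cell affect its old jobs only through one number, namely the time by which the required ones among them have to be finished. We do not enumerate this number. Instead, we compute a good value for it for each of polylogarithmically many cost classes.

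\subsection{Definition of the DP-table}

A \emph{partial labeling} of a cell $C$ chooses the labels of $J(C')$ for all cells $C'\subseteq C$ of positive height. For $t\in C$, let $X_C(t)$ be the union of the sets $X_l(C')$ over all pairs with $C'\subseteq C$ and $t\in C'^{(l)}$. The partial labeling is \emph{feasible} if $\fin(X_C(t))\le t$ for all $t\in C$, and its \emph{value} is $\min_{t\in C}(t-p(X_C(t)))$. For the root, this is the same notion of feasibility as before.

We call a cell $C$ \emph{active} if some job $j$ is not old for $C$ and satisfies $d_j<\en(C)$. Cells of height $0$ are inactive, and the parent of an active cell is active. Each job makes at most two cells of each height active. An inactive cell $C$ has only the empty partial labeling, which is feasible and has value $\beg(C)$. We treat it as the only entry for $C$ and do not store it explicitly.

Let $\epsilon':=\epsilon/\ell_{\max}$. A \emph{cost class} is the set $\{0\}$ or an interval $[(1+\epsilon')^i,(1+\epsilon')^{i+1})$ with $i\in\N_0$. Our table has one entry for each active cell $C$ and each cost class. The entry is empty or contains a feasible partial labeling of $C$ with a cost in this class. We represent it by its cost, its value, the labels of $J(C)$, and pointers to entries for the children of $C$.

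\subsection{Filling in the DP-table}

Consider an active cell $C$ with $k$ children. The next lemma shows how to combine their partial labelings.

\begin{lemma}\label{lem:recursion}
Consider a partial labeling of $C$, and let $v_l$ be the value of its restriction to $C^{(l)}$. It is feasible if and only if all these restrictions are feasible and $\fin(X_l(C))\le v_l$ for all $l\le k$. Its value is $\min_l(v_l-p(X_l(C)))$.
\end{lemma}

\begin{proof}
For $t\in C^{(l)}$ we have $X_C(t)=X_l(C)\cup X_{C^{(l)}}(t)$. The jobs in the first set are old for $C^{(l)}$ and those in the second set are not, so the former have smaller indices. By~\eqref{eq:concat}, $\fin(X_C(t))\le t$ holds if and only if $\fin(X_{C^{(l)}}(t))\le t$ and $\fin(X_l(C))\le t-p(X_{C^{(l)}}(t))$. Both claims follow by taking the minimum over $t\in C^{(l)}$.
\end{proof}

\begin{lemma}\label{lem:cell}
Fix a feasible partial labeling for each child of $C$. In time $(|J(C)|+1)(\log U)^{\poly(K)}$ we can compute a list of $(\log U)^{\poly(K)}$ labelings of $J(C)$ that extend them to feasible partial labelings of $C$, with the following property. For every labeling $x^*$ of $J(C)$ that gives a feasible extension, the list contains one that gives at least the same value and costs at most $(1+16\epsilon)\cost(x^*)$.
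\end{lemma}

\begin{proof}
Let $v_1,\dots,v_k$ be the values of the children. We label the pieces in the order $J_k(C),\dots,J_1(C)$ and branch over a list for each nonempty piece. Suppose that the pieces with an index larger than $i$ are labeled. Let $A_l$ be the set of their jobs with a label of at most $l$. We maintain that $\fin(A_l)\le v_l$ for all $l$, and we define
\[
c_l:=\min_{l'\ge l}\big(v_{l'}-p(A_{l'})\big).
\]
Suppose that we label $J_i(C)$ or further pieces, and let $Y_l$ be the newly labeled jobs with a label of at most $l$. By~\eqref{eq:concat}, $\fin(Y_l\cup A_l)\le v_l$ is equivalent to $\fin(Y_l)\le v_l-p(A_l)$. Since $Y_1\subseteq\dots\subseteq Y_k$, this holds for all $l$ if and only if $\fin(Y_l)\le c_l$ for all $l$.

We apply Lemma~\ref{lem:list} to the jobs $J_i(C)$ in reverse order, with the deadlines $c_i,\dots,c_k$, the labels $i,\dots,k+1$ (renumbered to start at $1$), and $\delta:=\epsilon$. By~\eqref{eq:ratio} we can take $\Lambda:=(2K)^\alpha$, and all numbers are bounded by $V=(KU)^{O(1)}$. We also have to check that $c_i\ge r_j$ for each $j\in J_i(C)$. For some $l\ge i$ and $t\in C^{(l)}$ we have $c_i=t-p(Y)$ with $Y:=A_l\cup X_{C^{(l)}}(t)$. By~\eqref{eq:concat}, $\fin(Y)\le t$. All jobs in $Y$ have a larger index than $j$. So if $Y\ne\emptyset$, then $r_j+p(Y)\le\fin(Y)\le t$. If $Y=\emptyset$, then $r_j\le d_j\le t$. In both cases $c_i\ge r_j$.

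Each labeling in the resulting list preserves the invariant $\fin(A_l)\le v_l$. As the sets $Y_l$ are nested, it replaces $(c_i,\dots,c_k)$ by its profile. For $l<i$, it replaces $c_l$ by the minimum of $c_l$ and the new $c_i$. After the last piece, Lemma~\ref{lem:recursion} shows that we have a feasible partial labeling of $C$ with value $c_1$.

Now let $c^*$ be the vector that we get at the same stage from the labels of $x^*$. We claim that at each stage some branch satisfies $c\ge c^*$ and has paid at most $1+16\epsilon$ times the cost of $x^*$ on each labeled piece. This holds initially. If it holds before piece $i$, then the labels of $x^*$ on $J_i(C)$ are feasible for $c^*$ and thus for $c$, and their profile with respect to $c$ is at least their profile with respect to $c^*$. So Lemma~\ref{lem:list} provides a branch for which the claim holds after piece $i$. At the end, this branch has value $c_1\ge c_1^*$.

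We branch at most $K$ times, each time into $(\log V)^{\poly(K\Lambda/\epsilon)}=(\log U)^{\poly(K)}$ options, where we use $1/\epsilon\le K$. This gives the bounds on the length of the list and on the running time.
\end{proof}

We process the active cells in order of increasing height. For a cell $C$, we try all ways to choose one nonempty entry for each child, and we apply Lemma~\ref{lem:cell} to each choice. For each cost class, we store a partial labeling of maximum value among those generated in this class. In the end, we output the cheapest entry of the root.

\begin{lemma}\label{lem:dp}
The DP computes a $(1+O(\epsilon))$-approximate solution for the labeling problem in time $n(\log U)^{\poly(K)}$.
\end{lemma}

\begin{proof}
We show by induction on $\ell$ that for each cell $C$ of height $\ell$ and each feasible partial labeling $x^*$ of $C$, there is an entry for $C$ with at least the same value and a cost of at most $(1+16\epsilon)(1+\epsilon')^\ell\cost(x^*)$. This is clear if $C$ is inactive. Otherwise, we replace the restrictions of $x^*$ to the children of $C$ by the entries from the induction hypothesis. Their values do not decrease. So by Lemma~\ref{lem:recursion}, the labels of $x^*$ on $J(C)$ still give a feasible partial labeling of at least the same value. By Lemma~\ref{lem:cell}, we therefore generate a partial labeling with at least the value of $x^*$ and a cost of at most $(1+16\epsilon)(1+\epsilon')^{\ell-1}\cost(x^*)$. The entry of its cost class has at least the same value and costs at most a factor of $1+\epsilon'$ more. For the root, we obtain a ratio of $(1+16\epsilon)(1+\epsilon')^{\ell_{\max}}=1+O(\epsilon)$.

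We have $\ell_{\max}=O(\log U)$, and each labeling costs at most $(KU)^{O(1)}$. Hence, there are $\poly(K,\log U)$ cost classes and $(\log U)^{\poly(K)}$ ways to choose entries for the children of a cell. The sum of $|J(C)|+1$ over all active cells is at most $4n\ell_{\max}$. After sorting the jobs, we find these cells and their pieces in time $n\cdot\poly(K,\log U)$. So the running time follows from Lemma~\ref{lem:cell}. All numbers that occur have $\poly(K,\log U)$ bits, so the bound also holds in the bit model.
\end{proof}

We run the DP for each of the $h^2$ grids and apply Lemma~\ref{lem:reduction} to the cheapest labeling found. Since $K=2^{O(1/\epsilon)}$, we obtain the following result.

\begin{theorem}\label{thm:general}
Fix $\alpha\in\N$. Consider instances with $r_1\le\dots\le r_n$, $d_1\le\dots\le d_n$, and $r_j\le d_j$ for all $j$, in which $n$ and all input numbers are at most $U$. There is a deterministic $(1+\epsilon)$-approximation algorithm for minimizing $\sum_jw_j\max\{0,C_j-d_j\}^\alpha$ preemptively on a single machine with running time $n(\log U)^{2^{O(1/\epsilon)}}$.
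\end{theorem}

For fixed $\epsilon$, this is polynomial in the input length. If all release times are $0$, then EDF does not preempt, so we get a PTAS for $1||\sum w_jT_j$.

For weighted flow time, we apply Theorem~\ref{thm:general} with $d_j=r_j$ and $\alpha=1$ to the instances from Lemma~\ref{lem:numbers}. They satisfy $\log U=O(\epsilon^{-1}\log(n/\epsilon))$. Since $(\log n)^s\le2^{s^2}\cdot2^{(\log\log n)^2}$ for each $s\ge0$, this proves our main result.

\begin{theorem}\label{thm:main}
There is a deterministic $(1+\epsilon)$-approximation algorithm for preemptive weighted flow time on a single machine that uses $n(\log n)^{2^{O(1/\epsilon)}}\le2^{2^{O(1/\epsilon)}}n^{1+o(1)}$ arithmetic operations. In particular, the problem admits an EPTAS.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{AHMVW17}
A.~Antoniadis, R.~Hoeksma, J.~Mei{\ss}ner, J.~Verschae, and A.~Wiese.
A QPTAS for the general scheduling problem with identical release dates.
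In \emph{ICALP}, 2017.

\bibitem{ARW23}
A.~Armbruster, L.~Rohwedder, and A.~Wiese.
A PTAS for minimizing weighted flow time on a single machine.
In \emph{STOC}, 2023. arXiv:2208.03127.

\bibitem{ARW24}
A.~Armbruster, L.~Rohwedder, and A.~Wiese.
Simpler constant factor approximation algorithms for weighted flow time -- now for any $p$-norm.
In \emph{SOSA}, 2024. arXiv:2308.06209.

\bibitem{ARW25}
A.~Armbruster, L.~Rohwedder, and A.~Wiese.
A $(2+\epsilon)$-approximation algorithm for the general scheduling problem in quasipolynomial time.
arXiv:2511.16536, 2025.

\bibitem{ARW26}
A.~Armbruster, L.~Rohwedder, and A.~Wiese.
Minimizing weighted flow time.
\emph{J. ACM}, 73(3), article 19, 2026.

\bibitem{AT18}
Y.~Azar and N.~Touitou.
Improved online algorithm for weighted flow time.
In \emph{FOCS}, 2018.

\bibitem{BC09}
N.~Bansal and H.-L. Chan.
Weighted flow time does not admit $O(1)$-competitive algorithms.
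In \emph{SODA}, 2009.

\bibitem{BP14}
N.~Bansal and K.~Pruhs.
The geometry of scheduling.
\emph{SIAM J. Comput.}, 43(5), 2014.

\bibitem{BGK18}
J.~Batra, N.~Garg, and A.~Kumar.
Constant factor approximation algorithm for weighted flow time on a single machine in pseudo-polynomial time.
In \emph{FOCS}, 2018.

\bibitem{Chan98}
T.~M. Chan.
Approximate nearest neighbor queries revisited.
\emph{Discrete Comput. Geom.}, 20, 1998.

\bibitem{CK02}
C.~Chekuri and S.~Khanna.
Approximation schemes for preemptive weighted flow time.
In \emph{STOC}, 2002.

\bibitem{CMSV17}
M.~Cheung, J.~Mestre, D.~B. Shmoys, and J.~Verschae.
A primal-dual approximation algorithm for min-sum single-machine scheduling problems.
\emph{SIAM J. Discrete Math.}, 31(2), 2017.

\bibitem{EL25}
L.~Epstein and A.~Levin.
An EPTAS for minimizing the total weighted completion time of jobs with release dates on uniformly related machines.
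In \emph{MFCS}, 2025.

\bibitem{FKL19}
U.~Feige, J.~Kulkarni, and S.~Li.
A polynomial time constant approximation for minimizing total weighted flow-time.
In \emph{SODA}, 2019.

\bibitem{Horn74}
W.~A. Horn.
Some simple scheduling algorithms.
\emph{Naval Res. Logist. Quart.}, 21, 1974.

\bibitem{LLLR84}
J.~Labetoulle, E.~L. Lawler, J.~K. Lenstra, and A.~H.~G. Rinnooy~Kan.
Preemptive scheduling of uniform machines subject to release dates.
In \emph{Progress in Combinatorial Optimization}, pages 245--261, 1984.

\bibitem{Lin26}
A.~Lindermayr.
Weighted flow time does not admit constant-competitive randomized algorithms.
arXiv:2611.30319, 2026.

\bibitem{MV18}
N.~Megow and J.~Verschae.
Dual techniques for scheduling on a machine with varying speed.
\emph{SIAM J. Discrete Math.}, 32(3), 2018. arXiv:1211.6216.

\bibitem{RW21}
L.~Rohwedder and A.~Wiese.
A $(2+\epsilon)$-approximation algorithm for preemptive weighted flow time on a single machine.
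In \emph{STOC}, 2021.

\end{thebibliography}

\end{document}
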